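\documentclass{amsproc}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\frmm}{\mathfrak{m}}
\newcommand{\llb}{[\negthinspace[}
\newcommand{\rrb}{]\negthinspace]}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
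\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Cont}{Cont}

\begin{document}

\title{Finiteness Theorems for the Dimensions of Jet Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The dimensions of the jet schemes form a basic numerical invariant of a singularity. The rate of growth of this sequence computes the log canonical threshold \cite{Mu}, and its supporting lines compute the minimal log discrepancies \cite{EMY}. This paper deals with the converse problem: how much of the sequence is determined by the log canonical threshold, or by finitely many of its terms? Our main result is that, in a fixed ambient dimension, the threshold determines the whole sequence up to finitely many possibilities.

Let $k$ be an algebraically closed field of characteristic zero and $X$ a scheme of finite type over $k$. The points of the jet scheme $J_m(X)$ are the morphisms $\Spec k[t]/(t^{m+1})\to X$. For a closed point $x\in X$, let $d_m(X,x)$ be the dimension of the fiber of $J_m(X)$ over $x$. If $X$ is a proper closed subscheme of a nonsingular variety $A$ of dimension $n$, then by \cite{Mu}
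\begin{equation}\label{eq_lct}
\lct_x(A,X)=n-\sup_{m\geq 0}\frac{d_m(X,x)}{m+1}.
\end{equation}
The singularities with given $n$ and given threshold usually do not form a bounded family. They need not be isolated, and there is no bound on the numerical data of their resolutions. Nevertheless, we have the following.

\begin{theorem}\label{thm_main}
Fix a positive integer $n$ and a number $\lambda>0$. As $A$ varies over the nonsingular varieties of dimension $n$, and $x\in X\subset A$ over the pointed proper closed subschemes with $\lct_x(A,X)=\lambda$, only finitely many sequences $(d_m(X,x))_{m\geq 0}$ occur.
\end{theorem}

When the threshold varies we get infinitely many sequences. These satisfy two strong Noetherian properties.

\begin{theorem}\label{thm_noetherian}
Consider the pointed schemes $(X,x)$ with $\dim T_xX\leq n$, for a fixed positive integer $n$.
\begin{enumerate}
\item[i)] For every sequence of real numbers $(h_m)_{m\geq 0}$ there is $m_0$, depending only on $n$ and on this sequence, such that if $d_m(X,x)\leq h_m$ for $m\leq m_0$, then $d_m(X,x)\leq h_m$ for all $m$.
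\item[ii)] Every infinite sequence $(X_j,x_j)$ has a subsequence along which all the numbers $d_m(X_j,x_j)$, for $m\geq 0$, are simultaneously nondecreasing.
\end{enumerate}
\end{theorem}

\bigskip

Assertion ii) says that the sequences of jet dimensions are well-quasi-ordered. It is an analogue of Maclagan's theorem on monomial ideals \cite{Ma}. Both assertions hold also for the numbers $\dim J_m(X)$, see Corollary~\ref{cor_global}. Another consequence is that a perturbation of high order of the equations of $X$ increases none of the $d_m(X,x)$, and it changes none of them if it preserves the threshold. The order that is needed depends only on $n$ and $\lambda$, see Corollary~\ref{cor_perturbation}.

The earlier results and conjectures of this kind concern sequences $h_m$ that are affine in $m$. De Fernex, Ein and Musta\c{t}\u{a} proved in \cite{dFEM} the ascending chain condition for the thresholds (\ref{eq_lct}), which is what remains of ii) after passing to rates of growth. Musta\c{t}\u{a} and Nakamura showed in \cite[\S 3]{MN} that, for fixed $n$ and $q$, the inequalities $\dim J_m(X)\leq (m+1)(n-q)$ can be checked on boundedly many jet schemes. The general affine case of i) is the jet-theoretic content of their conjecture on divisors computing minimal log discrepancies, which was proved for surfaces in \cite{MN} and for nonsingular threefolds by Kawakita \cite{Ka}. Ishii's Finite Determination Conjecture \cite{Is} is the assertion in i), in any characteristic, for varieties of dimension $d$ and for $h_m=(m+1)d-e$.

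Affine bounds see only the concave envelope of the sequence of jet dimensions, and this does not determine the sequence (see Example~\ref{ex_cusp}). The theorems above control every term. We have not seen them stated, or conjectured, in the literature. Our bounds are not explicit, and we prove nothing in positive characteristic.

The main step is a Boundedness Theorem for contact loci: if the orders of contact and the codimension can be chosen in a given semilinear set, then they can be chosen in a fixed finite subset of it. To argue by induction on the dimension, we allow equations with coefficients in $k\llb t\rrb$. The induction leads to families of finite type, which we treat using the weak toroidalization theorem of Abramovich, Denef and Karu \cite{AK}, \cite{ADK}. The use of toroidal morphisms to study arcs in families follows Denef \cite{De}. We also rely on the description of the codimension of contact loci by discrepancies, from \cite{ELM} and \cite{EM}, and on the limits of ideals introduced by de Fernex and Musta\c{t}\u{a} \cite{dFM} (see also \cite{Ko}).

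\bigskip

In \S 2 we fix the notation and recall what we need about contact loci. Section 3 treats families of finite type, and the Boundedness Theorem is deduced in \S 4. In \S 5 we combine it with an inequality obtained by letting two jets collide, and prove Theorem~\ref{thm_main} in a version for several subschemes. Theorem~\ref{thm_noetherian} and its consequences are in \S 6. An appendix contains the facts we use about semilinear sets and about limits of ideals.

\section{Contact loci: notation and basic properties}

We write $\NN$ for the nonnegative integers, $R=k\llb t\rrb$ and $R_M=R/(t^M)$. The arcs on $\AAA^n$ are the elements of $R^n$. A \emph{closed cylinder} $C\subseteq R^n$ is the inverse image of a closed subset $C_M$ of the affine space $R_M^n$, for some $M$. Its codimension and its irreducible components are defined using $C_M$, and they are independent of $M$. The empty set has codimension $\infty$.

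Let $\fra=(\fra_1,\ldots,\fra_s)$ be a tuple of ideals in $R[x]=R[x_1,\ldots,x_n]$. For $w\in\NN^s$ we put
$$\Cont^{\geq w}(\fra):=\{\gamma\in R^n\mid f(\gamma)\in t^{w_i}R\ \text{for all}\ i\ \text{and all}\ f\in\fra_i\}.$$
This is a closed cylinder. If $M\geq\max_iw_i$, then it is defined in $R_M^n$ and it depends only on the images of the ideals in $R_M[x]$.

Suppose now that $n\geq 1$ and that the $\fra_i$ are ideals in $k\llb x\rrb=k\llb x_1,\ldots,x_n\rrb$, whose maximal ideal we denote by $\frmm$. The same conditions define a closed cylinder contained in $(tR)^n$. Let $\delta_{\fra}(w)$ be its codimension in $R^n$, and put
$$\Gamma(\fra):=\{(w,c)\in\NN^s\times\NN\mid \delta_{\fra}(w)\leq c\}.$$
If $N\geq\max_iw_i$, then $\delta_{\fra}(w)$ does not change when each $\fra_i$ is replaced by $\fra_i+\frmm^N$.

If the $\fra_i$ are ideal sheaves on a nonsingular $n$--dimensional variety $A$ and $x\in A$, then we define $\delta_{\fra,x}$ and $\Gamma(\fra,x)$ by passing to $\widehat{\OO}_{A,x}\simeq k\llb x\rrb$. When $s=1$ and the ideal defines a subscheme $X$ through $x$, we have
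\begin{equation}\label{eq_delta}
\delta_{\fra,x}(0)=n,\qquad \delta_{\fra,x}(m+1)=(m+1)n-d_m(X,x).
\end{equation}

Two standard facts will be used several times. First, suppose that $H\to\AAA^1$ is a morphism of finite type with a section. If the fibers over all $\tau\neq 0$ have local dimension $\geq d$ along the section, then so does the fiber over $0$. This is Chevalley's Semicontinuity Theorem \cite[13.1.3]{EGA}. Second, $k^*$ acts on jets by rescaling $t$. A closed subset of $J_m(A)$ preserved by this action contains the constant jets over the closure of its image in $A$ (see \cite[\S 3]{EM}).

For a divisor $E$ over $A$, or over $\Spec k\llb x\rrb$, we denote by $a(E)$ its log discrepancy, that is, one more than its coefficient in the relative canonical divisor. Log resolutions over $\Spec k\llb x\rrb$ exist by \cite{Te}, and discrepancies have the usual properties in this setting. In particular, the divisors with center at the closed point are identified with the divisors over $\AAA^n$ with center at the origin, and this preserves $a(E)$. For these facts, see \cite[\S 2]{dFM} and \cite{JM}.

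\begin{proposition}\label{prop_formula}
Let $\fra_1,\ldots,\fra_s$ be nonzero ideals, either on $A$ in a neighborhood of $x$ or in $k\llb x\rrb$, and let $\delta$ be the corresponding function.
\begin{enumerate}
\item[i)] $\delta(w)$ is the minimum of $q\cdot a(E)$, over the integers $q\geq 1$ and the divisors $E$ with center at the given point such that $q\cdot\ord_E(\fra_i)\geq w_i$ for all $i$.
\item[ii)] Take a log resolution of the product of the $\fra_i$ with the ideal of the point. Let $E_j$ be its divisors and put $\alpha_{i,j}=\ord_{E_j}(\fra_i)$. Then $\delta(w)$ is the minimum of $\sum_ja(E_j)\nu_j$, over the $\nu_j\in\NN$ such that $\sum_j\alpha_{i,j}\nu_j\geq w_i$ for all $i$, $\bigcap_{\nu_j>0}E_j\neq\emptyset$, and $\nu_j>0$ for some $E_j$ that maps to the point.
\end{enumerate}
\end{proposition}

\begin{proof}
The two minima are equal. Indeed, given $q$ and $E$, the numbers $\nu_j=q\cdot\ord_E(E_j)$ satisfy the conditions in ii), and $q\cdot a(E)\geq\sum_ja(E_j)\nu_j$ because a reduced simple normal crossing pair is log canonical. Conversely, given $\nu$, the monomial valuation with weights $\nu$ at a generic point of $\bigcap_{\nu_j>0}E_j$ has the form $q\cdot\ord_E$, with $q\cdot a(E)=\sum_ja(E_j)\nu_j$.

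For ideals on $A$, the formula in ii) is due to \cite{EMY} and \cite{ELM}; see \cite[\S 7]{EM} for the version with several ideals. For ideals in $k\llb x\rrb$, neither side in i) changes when we add $\frmm^N$ to each ideal, with $N\geq\max_iw_i$. This reduces i) to the case of ideals on $\AAA^n$.
\end{proof}

A subset of $\NN^p$ is \emph{semilinear} if it is a finite union of translates of finitely generated submonoids. The properties of these sets are recalled in \S 7.1.

\begin{corollary}\label{cor_semilinear}
For every tuple $\fra$ of ideals in $k\llb x\rrb$, the set $\Gamma(\fra)$ is semilinear. If $\fra_i\not\subseteq\frmm^{\mu+1}$, then $w_i\leq\mu c$ for every $(w,c)\in\Gamma(\fra)$.
\end{corollary}

\begin{proof}
A zero ideal imposes no condition, so we may assume that all ideals are nonzero. By ii) above, $\Gamma(\fra)$ is a finite union of projections of sets defined by linear inequalities, and so it is semilinear. The second assertion follows from i) and from the well-known inequality $\ord_E(\fra_i)\leq\mu\cdot a(E)$.
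\end{proof}

\begin{example}\label{ex_cusp}
Let $X$ and $X'$ be defined in $\AAA^2$ by $(x^2+y^3)$ and by $(x^2,y^3)$, respectively. At the origin, both functions $\delta$ take the values $2,2,2,3,4,5,5$ for $w=0,\ldots,6$, and both thresholds are $5/6$. By \cite{EMY} we have $\mld(0;\AAA^2,qX)=\inf_w(\delta(w)-qw)$. For $q>5/6$ this is $-\infty$. For $0\leq q\leq 5/6$ the infimum is attained for some $w\leq 6$, since $\delta(w)\geq 5w/6$. Therefore $X$ and $X'$ have the same minimal log discrepancies for all $q\geq 0$. However, $d_6(X,0)=8$ and $d_6(X',0)=7$.
\end{example}

\section{Contact loci in families}

In this section and in the next one we fix a semilinear set $S\subseteq\NN^s\times\NN$ and an integer $\mu\geq 1$ such that
\begin{equation}\label{eq_slope}
w_i\leq\mu c\quad\text{for all}\ (w,c)\in S\ \text{and all}\ i.
\end{equation}
Let $\fra$ be a tuple of $s$ ideals in $R[x_1,\ldots,x_n]$, where we allow $n=0$, and let $b\in\NN$. We say that $(w,c)\in\NN^s\times\NN$ is \emph{$b$--admissible} for $\fra$ if
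$$(w,c+b)\in S\quad\text{and}\quad\codim\Cont^{\geq w}(\fra)\leq c.$$
In the induction in \S 4, the number $b$ will record the codimension contributed by the variables that have already been eliminated.

Let $P$ be an affine scheme of finite type over $k$, and let $\frA_1,\ldots,\frA_s$ be ideals in $\OO(P)[x_1,\ldots,x_n]$. An arc $\sigma\in P(R)$ gives, by pull-back, a tuple $\fra_{\sigma}$ of ideals in $R[x]$.

\begin{proposition}\label{prop_family}
There is $L$, depending only on $S$, $P$ and the $\frA_i$, with the following property. For every $\sigma\in P(R)$ and every $b\in\NN$, if $\fra_{\sigma}$ has a $b$--admissible pair, then it has one with $c\leq L(b+1)$.
\end{proposition}

We begin by describing the contact loci for the arcs that do not lie in a suitable proper closed subset of $P$. Assume that $P$ is a variety, and let $I$ be the set of those $i$ with $\frA_i\neq 0$. We apply \cite[Theorem~1.1]{ADK} to the morphism from the blowing-up of $P\times\AAA^n$ along $\prod_{i\in I}\frA_i$ to $P$, and to the inverse image of the center of the blowing-up. This gives a commutative diagram
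\[
\begin{CD}
Y @>>> P\times\AAA^n\\
@VV{\pi}V @VVV\\
B @>>> P
\end{CD}
\]
in which $Y$ and $B$ are nonsingular and the horizontal maps are projective and birational. It also gives open subsets $U_Y\subseteq Y$ and $U_B\subseteq B$, whose complements are simple normal crossing divisors, with the following properties.

\begin{enumerate}
\item[1)] The map $U_Y\to P\times\AAA^n$ is an open immersion. If the $E_j$ are the components of $Y\smallsetminus U_Y$, then $\frA_i\cdot\OO_Y=\OO_Y(-\sum_j\alpha_{i,j}E_j)$ for $i\in I$.
\item[2)] The morphism $\pi$ is toroidal. Explicitly, at every closed point of $Y$ and at its image there are formal coordinates $u_1,u_2,\ldots$ and $v_1,v_2,\ldots$, not necessarily vanishing at these points, such that $\prod_lu_l$ and $\prod_lv_l$ define the two boundary divisors, and each $\pi^*v_l$ is a monomial in $u_1,u_2,\ldots$.
\end{enumerate}

We call $E_j$ \emph{vertical} if $\pi(E_j)\subseteq B\smallsetminus U_B$, and \emph{horizontal} otherwise. We fix a proper closed subset $P'\subset P$ that contains the image of $B\smallsetminus U_B$, the locus over which $B\to P$ is not an isomorphism, and the complement of the image of $U_Y$.

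Let $\Omega$ be the cokernel of $\pi^*\Omega_B(\log)\to\Omega_Y(\log)$, where the logarithmic poles are along the boundary divisors. Since ${\rm char}(k)=0$, it follows from 2) that $\Omega$ is locally free of rank $n$. On $U_Y$ it is a quotient of $\Omega_{U_Y/P}$, which has the same rank, so it is freely generated there by $dx_1,\ldots,dx_n$. Hence the section $dx_1\wedge\ldots\wedge dx_n$ of $\wedge^n\Omega$ defines an effective divisor of the form $\sum_j\beta_jE_j$.

An arc $y$ on $Y$ is \emph{interior} if its generic point lies in $U_Y$. In this case we denote by $\nu(y)$ the vector of its orders along the $E_j$. For a vector $\nu$ we put
$$\alpha_i(\nu)=\sum_j\alpha_{i,j}\nu_j,\qquad\beta(\nu)=\sum_j\beta_j\nu_j,$$
with the convention that $\alpha_i(\nu)=\infty$ if $i\notin I$.

\begin{lemma}\label{lem_toroidal}
Let $w\in\NN^s$.
\begin{enumerate}
\item[i)] Suppose that $y\in Y(R)$ is an interior arc, with image $(\sigma,\gamma)$ in $P(R)\times R^n$, and that $\alpha_i(\nu(y))\geq w_i$ for all $i$. Then $\gamma$ lies on an irreducible component of $\Cont^{\geq w}(\fra_{\sigma})$ of codimension $\leq\beta(\nu(y))$.
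\item[ii)] Suppose that $\sigma\in P(R)\smallsetminus P'(R)$ and that $\Cont^{\geq w}(\fra_{\sigma})\neq\emptyset$. Then there is an interior arc $y\in Y(R)$ over $\sigma$ such that $\alpha_i(\nu(y))\geq w_i$ for all $i$ and
$$\beta(\nu(y))\leq\codim\Cont^{\geq w}(\fra_{\sigma}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For i), choose an affine neighborhood $V$ of $y(0)$ on which the dual of $\Omega$ has a basis $\partial_1,\ldots,\partial_n$. These are derivations of $\OO(V)$ that vanish on $\OO(P)$ and preserve the ideal of each $E_j$. By the Leibniz rule,
$$\Phi(g)=\sum_{p\in\NN^n}y^*(\partial_1^{p_1}\cdots\partial_n^{p_n}g)\,\frac{z_1^{p_1}\cdots z_n^{p_n}}{p_1!\cdots p_n!}$$
defines a ring homomorphism $\Phi\colon\OO(V)\to R\llb z_1,\ldots,z_n\rrb$. It agrees with $\sigma^*$ on $\OO(P)$. Since the $\partial_l$ preserve $\frA_i\cdot\OO_V$, it maps $\frA_i$ into $(t^{w_i})$.

Put $\phi=(\Phi(x_1),\ldots,\Phi(x_n))$. We see that $\phi(0)=\gamma$, and that $f(\phi)$ is divisible by $t^{w_i}$ for every $f$ in the $i^{\rm th}$ ideal of $\fra_{\sigma}$. The Jacobian matrix of $\phi$ at $z=0$ is $(y^*(\partial_lx_{l'}))_{l,l'}$, and its determinant has order $\beta:=\beta(\nu(y))$.

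Take $M$ larger than $\beta$ and than all $w_i$, and substitute $z_l=\sum_{e<M}z_{l,e}t^e$. We get a morphism
$$\Spec k\llb z_{l,e}\rrb\to\Cont^{\geq w}(\fra_{\sigma})_M\subseteq R_M^n$$
that takes the closed point to the truncation of $\gamma$, and whose differential at this point has rank $Mn-\beta$. Therefore $Mn-\beta$ of the coordinates on $R_M^n$ pull back to algebraically independent elements. The closure of the image is thus irreducible of dimension $\geq Mn-\beta$, which proves i).

For ii), let $W$ be a component of $\Cont^{\geq w}(\fra_{\sigma})$ of minimal codimension. Let $F=\bigcup_Mk(W_M)$, and let $\gamma\in F\llb t\rrb^n$ be the generic arc of $W$. No nonzero polynomial in $R[x]$ vanishes at $\gamma$, because $W$ contains a coset of $t^MR^n$ for $M\gg 0$. As the generic point of $\sigma$ lies in the image of $U_Y$, the generic point of $(\sigma,\gamma)$ lies in $U_Y$. By properness, $(\sigma,\gamma)$ lifts to an interior arc $y\colon\Spec F\llb t\rrb\to Y$. If $\nu=\nu(y)$, then $\alpha_i(\nu)\geq w_i$ for all $i$. Note that $\pi\circ y$ is obtained from the unique lifting of $\sigma$ to $B$, hence it is defined over $k$.

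A $k$--derivation $D$ of $F$ acts on $F\llb t\rrb$ through the coefficients. For every nonzero $g\in F\llb t\rrb$ we have $Dg/g\in F\llb t\rrb$, so $D\circ y^*$ defines a linear form on $y^*\Omega_Y(\log)$. Since $D$ vanishes on $R$, this form factors through $y^*\Omega$. It follows that $D\gamma$ lies in the image of
$$\Hom(y^*\Omega,F\llb t\rrb)\to F\llb t\rrb^n,\qquad\ell\mapsto(\ell(dx_1),\ldots,\ell(dx_n)),$$
which is a submodule of colength $\beta(\nu)$. On the other hand, in characteristic zero every $k$--derivation of $k(W_M)$ extends to $F$. Hence the truncations of the $D\gamma$ span an $F$--subspace of $(F[t]/(t^M))^n$ of dimension at least $\dim(W_M)$. Taking $M\gg 0$, we get $\beta(\nu)\leq\codim(W)$.

It remains to replace $y$ by an arc defined over $k$. Choose an affine neighborhood $V$ of $y(0)$ on which all $E_j$ are principal, and finitely many generators of the $k$--algebra $\OO(V)$, including equations for the $E_j$. Choose also $h\in\OO(P)[x]$ with $h(\sigma,\gamma)\neq 0$, such that $\{h\neq 0\}\subseteq U_Y\cap V$. We can write the generators as $g_l/h^r$, with $g_l\in\OO(P)[x]$. For a general $\gamma'\in W$, the functions $h$ and $g_l$ have the same orders along $(\sigma,\gamma')$ as along $(\sigma,\gamma)$. Therefore $(\sigma,\gamma')$ lifts to an interior arc in $V(R)$ with the same vector $\nu$.
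\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_family}]
We use induction on $\dim(P)$, the case $P=\emptyset$ being trivial. Every arc factors through an irreducible component of $P_{\rm red}$, so we may assume that $P$ is a variety and use the above notation. Let $L'\in\NN$ be a constant that works for $P'$. We need to consider only arcs $\sigma\notin P'(R)$.

Let $(w,c)$ be $b$--admissible for $\fra_{\sigma}$. By Lemma~\ref{lem_toroidal} ii), there is an interior arc $y$ over $\sigma$ whose vector $\nu=\nu(y)$ satisfies $\alpha_i(\nu)\geq w_i$ for all $i$ and $\beta(\nu)\leq c$. Choose coordinates $u_l$ at $y(0)$ as in 2), numbered so that $u_j$ defines $E_j$ whenever $\nu_j>0$. Giving an arc with center $y(0)$ is the same as giving arbitrary series $u_l(t)\in R$ with the prescribed constant terms. We put
$$T=\mu(L'+1)(b+1)$$
and distinguish two cases.

\smallskip

\noindent\emph{Case 1: some vertical $E_j$ has $\nu_j\geq T$.} For $\tau\in k$, let $y_{\tau}$ be obtained from $y$ by replacing $u_j(t)$ with $\tau u_j(t)$, and let $(\sigma_{\tau},\gamma_{\tau})$ be its image. Every truncation of $(\sigma_{\tau},\gamma_{\tau})$ depends polynomially on $\tau$. Hence, for $M\gg 0$, the sets $\Cont^{\geq w}(\fra_{\sigma_{\tau}})_M$ are the fibers of a closed subset $H$ of $\AAA^1\times R_M^n$.

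If $\tau\neq 0$, then $y_{\tau}$ is interior and $\nu(y_{\tau})=\nu$. By Lemma~\ref{lem_toroidal} i), $\gamma_{\tau}$ lies on a component of codimension $\leq c$ of the corresponding fiber. Since $H$ is closed, $\tau\mapsto\gamma_{\tau}$ gives a section of $H$ over all of $\AAA^1$. Chevalley's Theorem now shows that $\codim\Cont^{\geq w}(\fra_{\sigma_0})\leq c$. In other words, $(w,c)$ is $b$--admissible for $\fra_{\sigma_0}$.

The arc $y_0$ lies in $E_j$, so $\sigma_0\in P'(R)$. By induction, $\fra_{\sigma_0}$ has a $b$--admissible pair $(w',c')$ with $c'\leq L'(b+1)$. It follows from (\ref{eq_slope}) that $w'_i\leq\mu(c'+b)\leq T$ for all $i$. Since $\sigma_0\equiv\sigma$ modulo $t^T$, we have
$$\Cont^{\geq w'}(\fra_{\sigma_0})=\Cont^{\geq w'}(\fra_{\sigma}).$$
Therefore $(w',c')$ is $b$--admissible for $\fra_{\sigma}$.

\smallskip

\noindent\emph{Case 2: $\nu_j<T$ for all vertical $E_j$.} Let $J$ be the set of those $j$ such that $E_j$ is horizontal and $\nu_j>0$. If $j\in J$, then $u_j$ does not occur in any of the monomials $\pi^*v_l$, since otherwise $E_j$ would be vertical. We may thus replace $u_j(t)$ by any positive power of $t$ without changing $\pi\circ y$. Consequently, every vector $\nu'$ with
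\begin{equation}\label{eq_nu1}
\nu'_j\geq 1\ \text{for}\ j\in J,\qquad\nu'_j=\nu_j\ \text{for}\ j\notin J
\end{equation}
comes from an interior arc over $\sigma$. By Lemma~\ref{lem_toroidal} i), a pair $(w',c')$ is $b$--admissible for $\fra_{\sigma}$ as soon as there is such a $\nu'$ with
\begin{equation}\label{eq_nu2}
(w',c'+b)\in S,\qquad w'_i\leq\alpha_i(\nu')\ \text{for}\ i\in I,\qquad\beta(\nu')\leq c'.
\end{equation}

For a fixed $J$, the conditions (\ref{eq_nu1}) and (\ref{eq_nu2}) define a semilinear relation between the parameters $(b,(\nu_j)_{j\notin J})$ and the unknowns $(w',c',\nu')$. For our values of the parameters it has the solution $(w,c,\nu)$. By Lemma~\ref{lem_selection} in the Appendix, it has a solution with
$$c'\leq L_J\Big(1+b+\sum_{j\notin J}\nu_j\Big),$$
where $L_J$ is independent of $\sigma$ and $b$. Each $\nu_j$ in this sum is less than $T$, and there are only finitely many sets $J$. Hence $c'$ is bounded by a fixed multiple of $b+1$, and the proof is complete.
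\end{proof}

\section{The Boundedness Theorem}

We now remove the assumption that the ideals vary in a family of finite type. We keep the set $S$ satisfying (\ref{eq_slope}).

\begin{theorem}\label{thm_bounded}
For every $n\geq 0$ there is $L_n\in\NN$, depending only on $n$ and $S$, with the following property. For every tuple $\fra$ of ideals in $R[x_1,\ldots,x_n]$ and every $b\in\NN$, if $\fra$ has a $b$--admissible pair, then it has one with $c\leq L_n(b+1)$.
\end{theorem}

The induction on $n$ rests on the following description of the projections of a contact locus.

\begin{lemma}\label{lem_projection}
Let $n\geq 1$ and let $W$ be an irreducible component of $\Cont^{\geq w}(\fra)$ that contains $0$. Let $\rho$ be the largest integer such that $W\subseteq t^{\rho}R^n$. After reordering the variables, the first projection $W_M\to t^{\rho}R_M$ is dominant for all $M\gg 0$.
\end{lemma}

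\begin{proof}
Note that $\rho$ is finite, since $W$ is a nonempty cylinder. We may assume that the coefficient of $t^{\rho}$ in $x_1$ is not identically zero on $W$. As $0\in W$, this coefficient is then nonconstant. Let $M$ be larger than $\rho$ and than all $w_i$, put $F=k(W_M)$, and let $\gamma\in(F[t]/(t^M))^n$ be the generic jet of $W_M$. We can find a $k$--derivation $D$ of $F$ such that $D\gamma_1$ has order exactly $\rho$.

Consider new variables $\epsilon_0,\ldots,\epsilon_{M-1}$ and put $\epsilon=\sum_e\epsilon_et^e$. The operator $\sum_p\epsilon^pD^p/p!$ is a homomorphism of $R$--algebras
$$F[t]/(t^M)\to F\llb\epsilon_0,\ldots,\epsilon_{M-1}\rrb[t]/(t^M).$$
The image $\widetilde{\gamma}$ of $\gamma$ therefore gives a morphism from $\Spec F\llb\epsilon_0,\ldots,\epsilon_{M-1}\rrb$ to $\Cont^{\geq w}(\fra)_M$. The closure of its image is irreducible and contains $W_M$. Since $W_M$ is a component, this closure is $W_M$.

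Up to terms of degree $\geq 2$ in the $\epsilon_e$, we have $\widetilde{\gamma}_1=\gamma_1+\epsilon D\gamma_1$. Hence the coefficients of $t^{\rho},\ldots,t^{M-1}$ in $\widetilde{\gamma}_1$ have linearly independent linear parts. In particular, they are algebraically independent over $k$, which gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bounded}]
Note first that for a fixed $N$, Proposition~\ref{prop_family} applies to all tuples of ideals in $R[x]$ that contain $(x_1,\ldots,x_n)^N$. Indeed, let $r$ be the number of monomials of degree $<N$. Every submodule of $R^r$ is generated by $r$ elements. Hence each such ideal is generated by the monomials of degree $N$ and by $r$ polynomials of degree $<N$, and we can take for $P$ the affine space of all their coefficients. In particular, the theorem holds for $n=0$.

Suppose that $n\geq 1$ and that we have $L_{n-1}$. Let $(w,c)$ be a $b$--admissible pair for $\fra$ with $c$ minimal, and let $W$ be a component of $\Cont^{\geq w}(\fra)$ of codimension $\leq c$. After a translation by an element of $R^n$, we may assume that $0\in W$. Let $\rho$ be as in Lemma~\ref{lem_projection}. We claim that
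\begin{equation}\label{eq_claim}
c\leq\rho+L_{n-1}(b+\rho+1).
\end{equation}

For $z\in R$, let $\fra\vert_z$ be the tuple of ideals in $R[x_2,\ldots,x_n]$ obtained by setting $x_1=z$. By (\ref{eq_slope}), there are only finitely many pairs $(w',c')$ with $(w',c'+b+\rho)\in S$ and $c'\leq L_{n-1}(b+\rho+1)$. We fix $M\gg 0$, larger than all entries of $w$ and of these $w'$. The contact loci of $\fra\vert_z$ of these orders are then the fibers, over the class of $z$ in $R_M$, of the corresponding contact loci of $\fra$.

By the lemma, for $z$ in a dense open subset $U$ of $t^{\rho}R_M$, the fiber of $W_M$ over $z$ is nonempty, of codimension $\codim(W)-\rho$ in $R_M^{n-1}$. Therefore $(w,c-\rho)$ is $(b+\rho)$--admissible for $\fra\vert_z$. By induction, one of the above pairs $(w',c')$ is also $(b+\rho)$--admissible for $\fra\vert_z$. Some such pair works for all $z$ in a dense subset of $U$, and it follows that
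$$\codim\Cont^{\geq w'}(\fra)\leq c'+\rho.$$
Hence $(w',c'+\rho)$ is $b$--admissible for $\fra$, and the minimality of $c$ gives (\ref{eq_claim}).

If $\rho\leq b+1$, then $c\leq(2L_{n-1}+1)(b+1)$ and we are done. If $\rho>b+1$, then (\ref{eq_claim}) gives $c+b\leq(2L_{n-1}+2)\rho$. Using (\ref{eq_slope}), we deduce that
$$w_i\leq N\rho\ \text{for all}\ i,\quad\text{where}\ N=\mu(2L_{n-1}+2).$$
Put $\fra'_i=\fra_i+(x_1,\ldots,x_n)^N$. Since $W\subseteq t^{\rho}R^n$, we have $W\subseteq\Cont^{\geq w}(\fra')$, so $(w,c)$ is $b$--admissible for $\fra'$. The integer $N$ depends only on $n$ and $S$. By the first paragraph, $\fra'$ has a $b$--admissible pair $(w'',c'')$ with $c''\leq L(b+1)$, where $L$ depends only on $n$ and $S$. As $\fra_i\subseteq\fra'_i$, this pair is also $b$--admissible for $\fra$. We may therefore take $L_n$ to be any integer $\geq\max\{L,2L_{n-1}+1\}$.
\end{proof}

\begin{corollary}\label{cor_bounded}
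For every $n\geq 1$ there is a finite subset $S_0\subseteq S$ such that for every tuple $\fra$ of ideals in $k\llb x_1,\ldots,x_n\rrb$, if $\Gamma(\fra)$ meets $S$, then it meets $S_0$.
\end{corollary}

\begin{proof}
Let $(w,c)\in\Gamma(\fra)\cap S$. Replacing each $\fra_i$ by $\fra_i+\frmm^N$, with $N\geq\max_iw_i$, can only shrink $\Gamma(\fra)$, and it does not remove $(w,c)$. We may thus assume that the ideals come from $k[x]$. We extend them to $R[x]$ and add to the tuple the ideal $(x_1,\ldots,x_n)$. It is now enough to apply the theorem, with $b=0$, to the semilinear set
$$\{((w',1),c')\mid(w',c')\in S,\ c'\geq 1\}\subseteq\NN^{s+1}\times\NN.$$
This set satisfies (\ref{eq_slope}), and it contains $((w,1),c)$ because $c\geq n$.
\end{proof}

\section{Singularities with a given log canonical threshold}

Let $A$ be a nonsingular variety of dimension $n$, and let $\fra_1,\ldots,\fra_s$ be nonzero ideal sheaves that vanish at $x\in A$. Following \cite{LM}, the \emph{LCT-polytope} of $\fra$ at $x$ is the set of those $e\in\RR_{\geq 0}^s$ such that the pair $(A,\fra_1^{e_1}\cdots\fra_s^{e_s})$ is log canonical at $x$. When $s=1$, this is the interval between $0$ and the log canonical threshold. In view of (\ref{eq_delta}), Theorem~\ref{thm_main} is the case $s=1$ of the next result.

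\begin{theorem}\label{thm_polytope}
Fix $n$, $s$ and a polytope $\mathcal{P}\subset\RR^s$. Only finitely many functions $\delta_{\fra,x}\colon\NN^s\to\NN$ arise from triples $(A,\fra,x)$ as above whose LCT-polytope is $\mathcal{P}$.
\end{theorem}

The threshold is often computed only by divisors whose centers have positive dimension. The following lemma relates such divisors to the arcs through $x$. The degeneration in its proof is the one behind the factorization structure on spaces of arcs (see, for example, \cite{KV}).

\begin{lemma}\label{lem_collision}
Let $Z\subseteq A$ be an irreducible closed subset containing $x$, and let $(w',c')\in\NN^s\times\NN$. If $\delta_{\fra,z}(w')\leq c'+\dim(Z)$ for all $z$ in a dense subset of $Z$, then
$$\delta_{\fra,x}(w+w')\leq\delta_{\fra,x}(w)+c'\quad\text{for every}\ w\in\NN^s.$$
In particular, taking $Z=\{x\}$, we see that $\delta_{\fra,x}$ is subadditive.
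\end{lemma}

\begin{proof}
We may assume that $A$ is affine. Fix $M$ larger than all $w_i$ and $w'_i$. Let $C\subseteq J_{M-1}(A)$ be the set of jets over $x$ with order $\geq w_i$ along each $\fra_i$. Let $C'\subseteq J_{M-1}(A)$ be the set of all jets with order $\geq w'_i$ along each $\fra_i$.

Every component of $C$ is preserved by $k^*$, so $C$ has local dimension $Mn-\delta_{\fra,x}(w)$ at the constant jet over $x$. By hypothesis, the part of $C'$ lying over $Z$ has a component of dimension $\geq Mn-c'$ that dominates $Z$. This component is preserved by $k^*$, hence it also contains the constant jet over $x$.

The schemes $D_{\tau}=\Spec k[t]/(t^M(t-\tau)^M)$ form a finite flat family over $\AAA^1$. Let $H\to\AAA^1$ be the scheme of finite type whose fiber over $\tau$ consists of the morphisms $\gamma\colon D_{\tau}\to A$ such that
$$\gamma(0)=x\quad\text{and}\quad\gamma^*(\fra_i)\subseteq\big(t^{w_i}(t-\tau)^{w'_i}\big)\ \text{for all}\ i.$$
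These conditions are closed, since the subschemes defined by $t^{w_i}(t-\tau)^{w'_i}$ also form finite flat families. The constant maps with value $x$ give a section of $H$.

For $\tau\neq 0$ the fiber of $H$ is $C\times C'$, and its local dimension along the section is at least $2Mn-\delta_{\fra,x}(w)-c'$. The fiber over $0$ is the set of $(2M-1)$--jets over $x$ with order $\geq w_i+w'_i$ along each $\fra_i$, and its dimension is $2Mn-\delta_{\fra,x}(w+w')$. We conclude by Chevalley's Theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_polytope}]
We may assume that $\mathcal{P}$ is the LCT-polytope of some triple. Put
$$Q=\{w\in\RR_{\geq 0}^s\mid e\cdot w\leq 1\ \text{for all}\ e\in\mathcal{P}\}.$$
Let $\Sigma\subset\RR^s\times\RR$ be the cone over $Q\times\{1\}$, and let $\Lambda=\Sigma\cap\ZZ^{s+1}$.

Given a triple $(A,\fra,x)$ with polytope $\mathcal{P}$, choose a log resolution of $\fra_1\cdots\fra_s$. Let $E_j$ be those of its divisors whose image contains $x$, and put $\alpha_j=(\ord_{E_j}(\fra_i))_i\in\NN^s$. The polytope $\mathcal{P}$ is cut out in $\RR_{\geq 0}^s$ by the inequalities $e\cdot\alpha_j\leq a(E_j)$.

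Let $Q'$ be the convex hull of the points $\alpha_j/a(E_j)$ and of all points obtained from them by setting some coordinates equal to zero. We claim that $Q=Q'$. It is clear that $Q'\subseteq Q$. If $w\in\RR_{\geq 0}^s\smallsetminus Q'$, choose $e\in\RR^s$ such that $e\cdot w>\max_{v\in Q'}e\cdot v$. Replacing the negative entries of $e$ by zero does not change this maximum, and it does not decrease $e\cdot w$. After rescaling, we get $e\in\mathcal{P}$ with $e\cdot w>1$, which proves the claim.

In particular, $\Sigma$ is a rational polyhedral cone, and $\Lambda$ satisfies (\ref{eq_slope}) for some $\mu$. Moreover, Proposition~\ref{prop_formula} i) shows that $\Gamma(\fra,x)\subseteq\Lambda$.

\smallskip

We next show that every extremal ray of $\Sigma$ contains a nonzero lattice point $v$ such that
\begin{equation}\label{eq_stable}
\Gamma(\fra,x)+v\subseteq\Gamma(\fra,x)
\end{equation}
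for all triples with polytope $\mathcal{P}$. Let $u$ be the primitive lattice point on the ray. We apply Corollary~\ref{cor_bounded} to the sets
$$S_d=\{qu+(0,d)\mid q\geq 1\},\qquad 0\leq d<n,$$
and let $q_0$ be a positive integer that bounds the values of $q$ in the resulting finite subsets. This depends only on $n$ and $u$.

Consider any triple with polytope $\mathcal{P}$. Since $Q=Q'$, there are $j$ and $w'\leq\alpha_j$ such that $(w',a(E_j))$ is a positive multiple of $u$. Let $Z$ be the image of $E_j$ in $A$ and $d=\dim(Z)$. For a general $z\in Z$, the fiber of $E_j$ over $z$ is nonsingular, of codimension $d+1$ in the resolution, and none of its components lies in another exceptional divisor. Blowing up one of these components, we get a divisor with center $z$, with log discrepancy $a(E_j)+d$, and with order $\geq w'_i$ along each $\fra_i$. By Proposition~\ref{prop_formula} i), $\Gamma(\fra,z)$ meets $S_d$. Hence it contains $qu+(0,d)$ for some $1\leq q\leq q_0$.

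One value of $q$ works for all $z$ in a dense subset of $Z$. For this value, Lemma~\ref{lem_collision} gives $\Gamma(\fra,x)+qu\subseteq\Gamma(\fra,x)$. Therefore (\ref{eq_stable}) holds with $v=(q_0!)\,u$.

\smallskip

Let $G$ be the monoid generated by these points $v$, one for each extremal ray. Suppose that the theorem fails, so that we have an infinite sequence of pairwise distinct sets $\Gamma_1,\Gamma_2,\ldots$ of the form $\Gamma(\fra,x)$. Since $\Lambda$ is countable, after passing to a subsequence we may assume that their characteristic functions converge pointwise to that of a set $\Gamma_{\infty}\subseteq\Lambda$.

All $\Gamma_j$ are stable under adding elements of $G$, hence so is $\Gamma_{\infty}$. By Lemma~\ref{lem_module} in the Appendix, $\Gamma_{\infty}=F+G$ for a finite set $F$. For $j\gg 0$ we have $F\subseteq\Gamma_j$, and therefore $\Gamma_{\infty}\subseteq\Gamma_j$.

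On the other hand, the set $S=\Lambda\smallsetminus\Gamma_{\infty}$ is semilinear and satisfies (\ref{eq_slope}). Let $S_0$ be the finite subset given by Corollary~\ref{cor_bounded}. For $j\gg 0$ the set $\Gamma_j$ is disjoint from $S_0$, hence from $S$. We conclude that $\Gamma_j=\Gamma_{\infty}$ for all $j\gg 0$, a contradiction.
\end{proof}

\begin{remark}
In the setting of Theorem~\ref{thm_main}, the inclusion (\ref{eq_stable}) gives $p\geq 1$, depending only on $n$ and $\lambda$, such that $\lambda p\in\ZZ$ and
$$d_{m+p}(X,x)\geq d_m(X,x)+(n-\lambda)p\quad\text{for all}\ m\geq 0.$$
Since $d_m(X,x)\leq(m+1)(n-\lambda)$, this is an equality for $m\gg 0$. By the theorem, the point from which equality holds can be bounded in terms of $n$ and $\lambda$.
\end{remark}

\begin{example}
The number of sequences in Theorem~\ref{thm_main} cannot be bounded in terms of $n$ alone. The ideal $(x^p,y^q)$ has threshold $\frac{1}{p}+\frac{1}{q}$ at the origin of $\AAA^2$, and $\delta(w)=\lceil w/p\rceil+\lceil w/q\rceil$ for $w\geq 1$. For every divisor $r\leq N$ of $N^2$, the choice $p=N+r$, $q=N+N^2/r$ gives the threshold $1/N$. The corresponding functions are distinct, since $p$ is the largest $w$ with $\delta(w)=2$.
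\end{example}

\section{Finite determination}

We now let the threshold vary. The first assertion in Theorem~\ref{thm_noetherian} also has a version for several ideals, and these may be formal.

\begin{theorem}\label{thm_determination}
For every $n$, $s$ and every function $h\colon\NN^s\to\RR$, there is a finite set $F\subset\NN^s$ with the following property. If a tuple $\fra$ of ideals in $k\llb x_1,\ldots,x_n\rrb$ satisfies $\delta_{\fra}\geq h$ on $F$, then $\delta_{\fra}\geq h$ on $\NN^s$.
\end{theorem}

We deduce this from the following statement on sequences of ideals.

\begin{lemma}\label{lem_limit}
Let $\fra^{(j)}$ be a sequence of tuples of $s$ ideals in $k\llb x_1,\ldots,x_n\rrb$. After passing to a subsequence, there is a function $\delta\colon\NN^s\to\NN\cup\{\infty\}$ such that
\begin{enumerate}
\item[i)] for every $w$, we have $\delta_{\fra^{(j)}}(w)=\delta(w)$ for $j\gg 0$;
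\item[ii)] $\delta_{\fra^{(j)}}(w)\geq\delta(w)$ for all $j$ and all $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem_ultra} in the Appendix gives a subsequence and a tuple $\fra$ of formal ideals, over an algebraically closed extension of $k$, such that $\delta=\delta_{\fra}$ satisfies i). It is enough to show that $\delta_{\fra^{(j)}}\geq\delta$ on $\NN^s$ for all $j\gg 0$.

If $\fra_i=0$, then $\delta$ does not depend on $w_i$, while $\delta_{\fra^{(j)}}$ is nondecreasing in $w_i$. We may therefore discard this index. If no index is left, then all our functions are equal to $n$. Otherwise, by the same lemma we may assume that there is $\mu\geq 1$ such that no $\fra_i^{(j)}$ is contained in $\frmm^{\mu+1}$. Corollary~\ref{cor_semilinear} shows that
$$S=\{(w,c)\in\NN^s\times\NN\mid w_i\leq\mu c\ \text{for all}\ i\}\smallsetminus\Gamma(\fra)$$
is semilinear, and that it contains $\Gamma(\fra^{(j)})\smallsetminus\Gamma(\fra)$ for every $j$. Let $S_0$ be as in Corollary~\ref{cor_bounded}. By i), $\Gamma(\fra^{(j)})$ does not meet $S_0$ for $j\gg 0$. Hence it does not meet $S$, that is, $\Gamma(\fra^{(j)})\subseteq\Gamma(\fra)$.
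\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_determination}]
If there is no such $F$, then for every $j$ we can find $\fra^{(j)}$ such that $\delta_{\fra^{(j)}}\geq h$ on $\{0,\ldots,j\}^s$, but not on all of $\NN^s$. The function $\delta$ given by the lemma satisfies $\delta\geq h$, by i). Then ii) gives $\delta_{\fra^{(j)}}\geq h$ along a subsequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_noetherian}]
Near $x$, the scheme $X$ is a closed subscheme of a nonsingular variety of dimension $n$. After replacing $n$ by $n+1$, we may assume that it is a proper subscheme. Assertion i) now follows from Theorem~\ref{thm_determination} and (\ref{eq_delta}).

For ii), let $\delta_j$ and $\lambda_j$ be the function and the threshold attached to $(X_j,x_j)$. We look for a subsequence along which the functions $\delta_j$ are nonincreasing. If some threshold occurs infinitely often, then Theorem~\ref{thm_main} gives a constant subsequence. We may thus assume that the $\lambda_j$ are distinct, and that we have a function $\delta$ as in Lemma~\ref{lem_limit}. By (\ref{eq_lct}),
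$$\lambda_j=\inf_{w\geq 1}\frac{\delta_j(w)}{w}\geq\inf_{w\geq 1}\frac{\delta(w)}{w}.$$
After omitting at most one $j$, we may assume that the inequality is always strict.

It is enough to show that for every $i$ we have $\delta_j\leq\delta_i$ for all $j\gg 0$. Choose $p\geq 1$ with $\delta(p)<\lambda_ip$, and then $w_0\geq 1$ such that $\lceil w/p\rceil\delta(p)\leq\lambda_iw$ for $w\geq w_0$. For $j\gg 0$, the functions $\delta_j$ and $\delta$ agree at $p$ and at all $w<w_0$. Hence for $w<w_0$ we have $\delta_j(w)=\delta(w)\leq\delta_i(w)$. Since $\delta_j$ is nondecreasing, and subadditive by Lemma~\ref{lem_collision}, for $w\geq w_0$ we have
$$\delta_j(w)\leq\lceil w/p\rceil\delta(p)\leq\lambda_iw\leq\delta_i(w).$$
This proves ii).
\end{proof}

\begin{corollary}\label{cor_perturbation}
For every $n$ and $\lambda>0$ there is $N$ with the following property. Let $X$ and $X'$ be closed subschemes of a nonsingular $n$--dimensional variety $A$, passing through $x$, whose ideals agree modulo $\frmm_x^N$. If $\lct_x(A,X)=\lambda$, then
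$$d_m(X',x)\leq d_m(X,x)\quad\text{for all}\ m\geq 0.$$
Equality holds for all $m$ if and only if $\lct_x(A,X')=\lambda$.
\end{corollary}

\begin{proof}
Choose $m_0$ such that the finitely many sequences in Theorem~\ref{thm_main} are distinguished by their terms of index $\leq m_0$, and such that Theorem~\ref{thm_noetherian} i) holds with this $m_0$ when $(h_m)$ is any one of them. If $N=m_0+1$, then $d_m(X',x)=d_m(X,x)$ for $m\leq m_0$. This gives the inequalities, and also the equalities when the thresholds agree. The converse follows from (\ref{eq_lct}).
\end{proof}

\begin{corollary}\label{cor_global}
Both assertions in Theorem~\ref{thm_noetherian} hold for the sequences $(\dim J_m(X))_{m\geq 0}$, when $X$ varies over the nonempty schemes of finite type all of whose tangent spaces have dimension $\leq n$.
\end{corollary}

\begin{proof}
Each function $x\mapsto d_m(X,x)$ is upper semicontinuous, since it is the local dimension of the fibers of $J_m(X)\to X$ along the constant jets. Given an irreducible closed subset $Z\subseteq X$, we apply Theorem~\ref{thm_noetherian} i) with $h_m=\min_{z\in Z}d_m(X,z)$. It follows that the whole sequence $(d_m(X,z))_m$ is constant on a dense open subset of $Z$. By Noetherian induction, $X$ is a finite union of irreducible locally closed subsets $Z_l$ on which this sequence is constant. If $z_l\in Z_l$, then
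$$\dim J_m(X)=\max_l\big(\dim(Z_l)+d_m(X,z_l)\big)\quad\text{for all}\ m.$$
The first assertion follows by applying Theorem~\ref{thm_noetherian} i) to the sequences $(h_m-e)_m$, for $0\leq e\leq n$.

By Theorem~\ref{thm_noetherian} ii), the sequences $(e+d_m(X,x))_m$ with $0\leq e\leq n$ are well-quasi-ordered. By Higman's Lemma \cite{Hi}, the same holds for the finite sets of such sequences, where one set precedes another if each of its elements is bounded above by an element of the other. Taking maxima gives the second assertion.
\end{proof}

\begin{remark}
The inequalities in Theorem~\ref{thm_noetherian} cannot be reversed. If $X_N$ is defined by $x^N$ in $\AAA^1$, then $d_m(X_N,0)=m-\lfloor m/N\rfloor$. These sequences form an infinite strictly increasing chain, and the condition $d_m\geq m$ for all $m$ cannot be checked on finitely many terms.
\end{remark}

\section{Appendix}

\subsection{Semilinear sets}

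By a theorem of Ginsburg and Spanier \cite{GS}, the semilinear sets are exactly the subsets of $\NN^p$ definable in Presburger arithmetic. In particular, this class contains the sets defined by linear inequalities with integer coefficients, and it is closed under Boolean operations, products and projections. We denote by $|u|$ the sum of the entries of a vector $u$.

\begin{lemma}\label{lem_selection}
If $T\subseteq\NN^p\times\NN^q$ is semilinear, then there is $L$ such that for every $u$ in the first projection of $T$ we can find $(u,v)\in T$ with $|v|\leq L(|u|+1)$.
\end{lemma}

\begin{proof}
We may assume that $T=(u_0,v_0)+\sum_{j=1}^r\NN\cdot(u_j,v_j)$. Consider a point of $T$ over $u$, with coefficients $n_1,\ldots,n_r$. We may replace $n_j$ by zero whenever $u_j=0$. The remaining coefficients satisfy $n_j\leq|u|$, so we can take $L=\sum_{j=0}^r|v_j|$.
\end{proof}

\begin{lemma}\label{lem_module}
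Let $G\subseteq\NN^p$ be a finitely generated monoid, and let $\Lambda$ be the set of lattice points in the real cone that it spans. If $\Gamma\subseteq\Lambda$ satisfies $\Gamma+G\subseteq\Gamma$, then $\Gamma=F+G$ for a finite set $F$. In particular, $\Gamma$ is semilinear.
\end{lemma}

\begin{proof}
Write a point of $\Lambda$ as a nonnegative real combination of fixed generators of $G$, and subtract the integer parts of the coefficients. The result lies in a fixed finite subset of $\Lambda$. Hence $k[\Lambda]$ is a finitely generated module over the Noetherian ring $k[G]$. The span of $\Gamma$ is a submodule, so it is generated by finitely many monomials.
\end{proof}

\subsection{Limits of ideals}

The construction below is the one used in \cite{dFM} for log canonical thresholds.

\begin{lemma}\label{lem_ultra}
Let $\fra^{(j)}$ be a sequence of tuples of $s$ ideals in $k\llb x\rrb$. There is a tuple $\fra$ of ideals in $k'\llb x\rrb$, for an algebraically closed extension $k'$ of $k$, such that the following hold after passing to a subsequence.
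\begin{enumerate}
\item[i)] For every $w\in\NN^s$, we have $\delta_{\fra^{(j)}}(w)=\delta_{\fra}(w)$ for $j\gg 0$.
\item[ii)] If $\fra_i\neq 0$, then $\fra_i^{(j)}$ and $\fra_i$ have the same order at the origin for $j\gg 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on $\NN$, and let $k'$ be the corresponding ultrapower of $k$. For every $N$, the ring $k'[x]/\frmm^N$ is the ultrapower of $k[x]/\frmm^N$. The ultraproduct of the images of the $\fra_i^{(j)}$ is an ideal $I_{i,N}$ in this ring. The maps $I_{i,N+1}\to I_{i,N}$ are surjective, hence the projective limit is an ideal $\fra_i\subseteq k'\llb x\rrb$ whose image modulo $\frmm^N$ is $I_{i,N}$.

Given $w$, take $N>\max_iw_i$ and let $r=\dim_kk[x]/\frmm^N$. For every $i$ and $j$, choose $r$ elements that span the image of $\fra_i^{(j)}$ over $k$. The elements that they define in the ultrapower span $I_{i,N}$ over $k'$. By Chevalley's Theorem, the codimension of the contact locus of order $w$ is a constructible function, defined over $\QQ$, of the coefficients of such spanning sets. It follows from \L o\'{s}'s Theorem that the set of those $j$ with $\delta_{\fra^{(j)}}(w)=\delta_{\fra}(w)$ belongs to the ultrafilter. The same is true for the condition in ii). There are countably many conditions, so a diagonal argument gives the required subsequence.
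\end{proof}

\end{document}
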